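\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
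\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\sffamily\bfseries The $2$-primary class groups of $K(\sqrt{n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be any number field and let $n$ vary over squarefree rational integers. For every $k$ we give a formula for the $2^k$-rank of $\Cl(K(\sqrt n))$ in terms of the Frobenius classes of the primes dividing $n$, with an error that is bounded in probability. If the normal closure of $K$ does not contain $\sqrt{-1}$, we prove that the errors have a limiting distribution, jointly for all $k$. The main ingredient is an asymptotic formula for the average size of Selmer groups in quadratic twist families of finite $2$-primary Galois modules.
\end{abstract}

\section{Introduction}

The heuristics of Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM} model the $p$-part of the class group in a family of number fields by a random module, as long as $p$ is a good prime for the family. At the other primes, ramification can force the class group to be large. There are then two problems: to find the part that is forced, and to find the distribution of the rest. For quadratic fields and $p=2$, genus theory solves the first. The answer to the second was conjectured by Gerth \cite{Ge}, and proved by Fouvry--Kl\"uners \cite{FK} for the $4$-rank and by Smith \cite{Sm1,Sm2} in full.

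Now fix a number field $K$ and put $K_n=K(\sqrt n)$ for squarefree $n\in\Z$. Here the forced part goes beyond the $2$-torsion. Fouvry--Koymans--Pagano \cite{FKP} for $K=\Q(i)$, and Koymans--Morgan--Smit \cite{KMS} for all quadratic $K$, found an exact formula for the $4$-rank of $\Cl(K_n)$, valid for $100\%$ of $n$. Its main term counts the inert primes dividing $n$. Xu--Zhu \cite{XZ} treat the $8$-rank in certain imaginary biquadratic families. For related phenomena in abelian extensions see \cite{KP,KL}.

In this paper we consider the whole $2$-Sylow subgroup, for $K$ of any degree. Let $\widetilde K$ be the normal closure of $K$, let $\Delta$ be the discriminant of $K$, and let $\Lambda=\Z_2[\Hom(K,\overline\Q)]$ be the permutation lattice. For $k\ge1$ define
\begin{equation}\label{eq:ell}
\ell_k(n)=\max_{\Lambda\subseteq\Lambda'\subseteq2^{1-k}\Lambda}\ \sum_{p\mid n,\ p\nmid2\Delta}\dim_{\F_2}(\Lambda'/2\Lambda')^{\mathrm{Frob}_p},
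\end{equation}
where $\Lambda'$ runs over the $\Gal(\widetilde K/\Q)$-stable lattices. Define the integer $e_k(n)$ by
\[
|\Cl(K_n)[2^k]|=2^{\ell_k(n)+e_k(n)},
\]
and put $\ell_0=e_0=0$. The $2^k$-rank of $\Cl(K_n)$ is then $(\ell_k-\ell_{k-1})+(e_k-e_{k-1})$. By the Jordan--Zassenhaus theorem there is $k_0=k_0(K)$ such that $\ell_k=\ell_{k_0}$ for $k\ge k_0$.

\begin{theorem}\label{thm:A}
Let $K$ be a number field and let $k\ge1$. Then $e_k(n)$ is bounded in probability: the upper density of the squarefree $n$ with $|e_k(n)|>C$ tends to $0$ as $C\to\infty$.
\end{theorem}

For $k=1$ this is genus theory. If $K$ is quadratic, then $\ell_2-\ell_1$ counts the odd inert primes dividing $n$, in agreement with \cite{KMS}, and $k_0=2$. If $K$ is multiquadratic of degree $2^m$, then a lattice with trivial action modulo $2$ first appears in \eqref{eq:ell} for $k=m+1$. So the $2^{m+1}$-rank typically has order of magnitude $\log\log|n|$, whereas the $2^{m+2}$-rank is bounded in probability.

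In general the multidimensional Erd\H{o}s--Kac theorem gives the following consequence. For each conjugacy class $C$ of $\Gal(\widetilde K/\Q)$, of density $\delta_C$, let $\xi_C$ be a centred normal variable of variance $\delta_C$, the $\xi_C$ being independent. Let $a_k$ be the maximum of $\sum_C\delta_C\dim(\Lambda'/2\Lambda')^{g_C}$ over the lattices in \eqref{eq:ell}, where $g_C\in C$. Let $M_k$ be the maximum of $\sum_C\xi_C\dim(\Lambda'/2\Lambda')^{g_C}$ over the lattices attaining $a_k$, and put $a_0=M_0=0$.

\begin{corollary}
Let $K$ be a number field and let $k\ge 1$. For squarefree $|n|\le X$ and $X\to\infty$,
\[
\frac{\mathrm{rk}_{2^k}\Cl(K_n)-(a_k-a_{k-1})\log\log X}{\sqrt{\log\log X}}
\]
converges in distribution to $M_k-M_{k-1}$.
\end{corollary}

Our main result concerns the second problem. The sequence $e(n)=(e_k(n))_k$ is eventually constant, and together with the local quantities $\ell_k(n)$ it determines the group $\Cl(K_n)[2^\infty]$.

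\begin{theorem}\label{thm:B}
Let $K$ be a number field with $\sqrt{-1}\notin\widetilde K$. There is a probability measure $\nu_K$ on the countable set of eventually constant integer sequences such that, for every such sequence $e$,
\[
\lim_{X\to\infty}\frac{|\{n\text{ squarefree}:|n|\le X,\ e(n)=e\}|}{|\{n\text{ squarefree}:|n|\le X\}|}=\nu_K(e).
\]
In particular $2^{k_0}\Cl(K_n)[2^\infty]$ has a limiting distribution. The squarefree $n$ for which $\Cl(K_n)$ has an element of order $2^k$ have upper density $O_K(k2^{-k})$.
\end{theorem}

This applies, for example, to every totally real $K$. We construct $\nu_K$ from its moments, and we do not have a closed formula for it in general. Its first layer is described by Cohen--Lenstra corank distributions over finite extensions of $\F_2$; see Remark \ref{rem:CL}. When $\sqrt{-1}\in\widetilde K$, quadratic reciprocity can create further main terms in the moments, and we prove only Theorem \ref{thm:A} and its corollary.

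\begin{remark}
The closest earlier result is Smith's distribution theorem \cite[Theorem 2.14]{Sm2}. It requires a module that is potentially favored and uncofavored, with no extra automorphisms and no universal Selmer elements. The module $\Lambda\otimes\Q_2/\Z_2$ fails these conditions for every $K\ne\Q$. Our Theorems \ref{thm:mean} and \ref{thm:law} assume none of them, though the limit law excludes self-dual modules such as those coming from abelian varieties. For work beyond Smith's conditions in that setting see \cite{Sm3,BM}.

Theorem \ref{thm:A} is the easier of our two results. It is an instance of the principle of Koymans--Smith \cite{KS} that Selmer groups are about as large as Tamagawa ratios force them to be. They prove this principle when the Galois module is constant in the family, extending \cite[Theorem 2.6]{Sm2}.
\end{remark}

\subsection{Sketch of the proof of Theorem \ref{thm:B}}
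Up to explicit factors, $|\Cl(K_n)[2^{k+1}]|$ is the number of Selmer cocycles of the twist of $E=2^{-k}\Lambda/\Lambda$. Every submodule $U$ gives a lower bound $\cT(U)$ for this number, by the Greenberg--Wiles formula. We show that on average the number equals
\begin{equation}\label{eq:intro}
\sum_U\cT(U)\sum_{x,y}e^{2\pi i\,\CT(x,y)}.
\end{equation}
Here $U$ runs over the submodules for which $\cT(U)$ is essentially maximal, $\CT$ is the Cassels--Tate pairing, and $x,y$ run over certain ``systematic'' Selmer cocycles of $U^*$ and $E/U$ that are present for all twists. Applied to direct sums, this gives all joint moments.

Formula \eqref{eq:intro} is proved by induction, and each step needs cancellation in a sum of Cassels--Tate pairings. As in Smith's work, we obtain it from alternating sums over cubes of twists. We compute these with a presentation of the Galois group in the style of Koch \cite{Ko} and with Magnus expansions, as in Morishita's theory of Milnor invariants of primes \cite{Mo}. The main difficulty is that systematic cocycles may occur on both sides of the pairing; Proposition \ref{prop:cube} allows for this. We choose the presentation at random, so that we never need the governing fields to exist. The resulting saving beats every power of $\log X$, so we can simply sum over all candidates for Selmer cocycles. The step for modules killed by $2$ follows the analysis of unlinked indices of Heath-Brown \cite{HB}, Fouvry--Kl\"uners \cite{FK} and Smith \cite{Sm2}.

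\subsection{Layout of the paper}
Section \ref{s:selmer} introduces the Selmer groups, and Section \ref{s:cubes} contains the algebra of cubes of twists. The analytic estimates are in Section \ref{s:grids}. In Section \ref{s:mean} we prove \eqref{eq:intro} and pass from moments to distributions. Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{s:class}.

\subsection{Conventions}
Homomorphisms and cochains are continuous, and generators are topological generators. We write $G_v$ for the absolute Galois group of $\Q_v$ and $\chi_n$ for the character of $\Q(\sqrt n)$. We fix a generator of $\Z_2(1)$ and use it to identify $\mu=\mu_{2^\infty}$ with $\Q_2/\Z_2$ as a group. We identify $\F_2$ with $\mu[2]$ and put $\psi(t)=e^{2\pi it}$. The dual of a finite $2$-primary module is $E^*=\Hom(E,\mu)$. The letter $c$ denotes a small positive constant. Implied constants may depend on the fields, modules and set $\Sigma$ under discussion, unless we say otherwise.

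\section{Selmer groups}\label{s:selmer}

Fix $N\ge1$ and a finite Galois extension $L/\Q$ containing $\mu_{2^{N+1}}$, with group $G$. Fix a finite set $\Sigma$ of places containing $2$, $\infty$ and the primes ramified in $L$, with embeddings $G_v\to G_\Q$ for $v\in\Sigma$. We take $\Sigma$ so large that these $G_v$ generate $G$ and the ring of $\Sigma$-integers of $L$ is principal. We restrict $n$ to a fixed class in $\prod_{v\in\Sigma}\Q_v^*/\Q_v^{*2}$. From now on $p$ and $q$ denote primes outside $\Sigma$, and $S=\Sigma\cup\{p\mid n\}$.

Let $\mathcal C$ be a set of representatives for the conjugacy classes of $G$. For each $p$, let $\tau_p\in G_p$ generate tame inertia and map to our generator of $\Z_2(1)$, and let $\varphi_p$ be a Frobenius element. We embed $G_p$ in $G_\Q$ so that the image $g_p\in G$ of $\varphi_p$ lies in $\mathcal C$. We call $g_p$ the \emph{type} of $p$, and we call $p$ \emph{split} if $g_p=1$. Let $\omega_g(n)$ count the $p\mid n$ of type $g$. We consider only $n$ with all $\omega_g(n)>0$. Then $\Gal(L(\sqrt n)/\Q)=G\times\langle\tau\rangle$, where $\tau$ is the image of $\tau_p$ for any $p\mid n$. For $p\mid n$, let $\sigma_p$ be whichever of $\varphi_p$, $\varphi_p\tau_p$ lies in the kernel of $\chi_n$.

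\subsection{Selmer modules}
\emph{A $G$-module used as coefficients for cocycles is always twisted by $\chi_n$.} For $p\mid n$ we identify $a\in Z^1(G_p,E)$ with the pair $(a(\tau_p),a(\sigma_p))$. This can be any $(u,s)\in E^2$ with $(1-g_p)u=2s$. Evaluating the cup product on the tame relation gives the local Tate pairing, up to a sign independent of $p$:
\begin{equation}\label{eq:tate}
(x,a)_p=\langle x(\sigma_p),g_pa(\tau_p)\rangle+\langle x(\tau_p),a(\sigma_p)\rangle+\tfrac{p-1}2\langle x(\tau_p),a(\tau_p)\rangle .
\end{equation}

\begin{mydef}
A \emph{Selmer module} is a finite $G$-module $E$ killed by $2^N$, with groups of local cocycles $Z_v(E)$ for $v\in\Sigma$ and $Z_g(E)\subseteq E^2$ for $g\in\mathcal C$. These must contain the coboundaries, and we require $Z_1(E)=E\times0$. For $p\mid n$ put $Z_p(E)=Z_{g_p}(E)$. Let $Z^1_S(E)$ be the group of cocycles of $G_\Q$ unramified outside $S$, and let $Z(E)$ be the subgroup of those lying in $Z_v(E)$ at every $v\in S$.

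We call $E$ \emph{asymmetric} if some $\iota\in\mathcal C$ with $\iota(\sqrt{-1})=-\sqrt{-1}$ acts trivially on $E$ and satisfies $Z_\iota(E)=E\times0$.
\end{mydef}

Submodules and quotients inherit local conditions by intersection and image, and $E^*$ is given the annihilators. By \eqref{eq:tate} these are again Selmer modules. Put
\[
\cT(E)=\prod_{v\in S}\frac{|Z_v(E)|}{|E|},\qquad t_g(E)=\log_2\frac{|Z_g(E)|}{|E|},\qquad t(E)=\sum_{g\in\mathcal C}\omega_g(n)t_g(E).
\]
Then $\cT(E)/2^{t(E)}$ is independent of $n$. In terms of cocycles, the Greenberg--Wiles formula \cite[8.7.9]{NSW} reads
\begin{equation}\label{eq:GW}
|Z(E)|=\cT(E)\,|Z(E^*)|.
\end{equation}

A submodule of $E$ is \emph{optimal} if it maximises $t$, and we write $t_{\max}(E)$ for the maximum. We call $E$ \emph{nonpositive} if $t_{\max}(E)=0$, and \emph{balanced} if moreover $t(E)=0$. These notions depend on $n$. A \emph{morphism} is a $G$-homomorphism respecting the groups $Z_g$, $g\in\mathcal C$.

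\begin{lemma}\label{lem:opt}
\textup{(a)} Sums and intersections of optimal submodules are optimal, and $t_{\max}$ is additive on direct sums. If $U\subseteq E$ is optimal, then $E/U$ and $U^*$ are nonpositive.

\textup{(b)} A morphism $f$ from a balanced module $E$ to a nonpositive module has balanced kernel and image, and each $Z_g(E)\to Z_g(f(E))$ is onto.
\end{lemma}

\begin{proof}
We have $t(E)=t(U)+t(E/U)$, and $t(E^*)=-t(E)$ by local duality. Hence a morphism $f$ with source $E$ satisfies $t(E)\le t(\ker f)+t(f(E))$, with equality exactly when each $Z_g(E)\to Z_g(f(E))$ is onto. This gives (b). For (a), apply the inequality to $U\oplus U'\to U+U'$, and to the projection of a submodule of a direct sum to one summand.
\end{proof}

For $y\in Z_S^1(E)$ let $U(y)=y(G_{L(\sqrt n)})$, a submodule of $E$. We call $y$ \emph{systematic} if $U(y)=0$, that is, if $y$ comes from $G\times\langle\tau\rangle$. The systematic elements of $Z(E)$ form a group $Z_{\rm sys}(E)$ that is independent of $n$.

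\subsection{The Cassels--Tate pairing}
Let $M\subseteq E$, $x\in Z^1_S(M^*)$ and $y\in Z^1_S(E/M)$. Let $\by=(y_v)_{v\in S}$ be local cocycles in $E$ lifting $y$, and choose unramified lifts $y_v$ outside $S$. Lift $y$ to a cochain $h$ in $E$. Since $H^3(G_\Q,\mu)=0$, there is a cochain $\epsilon$ with $d\epsilon=-x\cup dh$. Put
\begin{equation}\label{eq:Bdef}
B(x,\by)=\sum_v\mathrm{inv}_v\big(\epsilon-x\cup(h-y_v)\big).
\end{equation}
We use Poitou--Tate duality in the following form, which holds for arbitrary local conditions over any number field; see \cite[Theorem 1.3 and Section 3]{MS} and \cite[8.6.7, 8.6.10]{NSW}.

\begin{theorem}[Poitou--Tate, Morgan--Smith]\label{thm:PT}
\textup{(a)} The value $B(x,\by)$ is independent of the choices, bi-additive, and compatible with enlarging $M$. Adding $a_v\in Z^1(G_v,M)$ to $y_v$ adds $(x,a_v)_v$ to it.

\textup{(b)} It vanishes for all $x$ if and only if $y$ has a lift in $Z^1_S(E)$ that differs from $y_v$ by a coboundary of $M$ at each $v\in S$.

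\textup{(c)} Taking $y_v\in Z_v(E)$ defines a pairing $\CT\colon Z(M^*)\times Z(E/M)\to\Q_2/\Z_2$, whose kernels are the images of $Z(E^*)$ and $Z(E)$.
\end{theorem}

\begin{lemma}\label{lem:shift}
Let $M\subseteq M'\subseteq E$, $x\in Z(M^*)$ and $y'\in Z(E/M')$. Then
\[
\cT(M)\sum_{y\in Z(E/M),\ y\mapsto y'}\psi(\CT(x,y))=\cT(M')\sum_{x'\in Z(M'^*),\ x'\mapsto x}\psi(\CT(x',y')).
\]
\end{lemma}

\begin{proof}
If both sums are nonempty, all their terms are equal and we apply \eqref{eq:GW} to $M'/M$. If the right sum is empty, then $\CT(x,\cdot)$ is nontrivial on $Z(M'/M)$, so the left sum vanishes. The remaining case is symmetric.
\end{proof}

\section{Cubes of twists}\label{s:cubes}

\subsection{A presentation}
Let $\fG$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of $L$. All our global cocycles factor through $\fG$. For a group mapping to $G$, a subscript $L$ denotes the kernel. Choose finitely many generators of each $G_v$, $v\in\Sigma$, and call them the \emph{$\Sigma$-generators}. Form the free profinite group on these and the $\tau_p$, and let $\fF$ be its largest quotient in which the kernel of the map to $G$ is pro-$2$. Then $\mathrm{cd}_2\,\fF\le1$. Let $\fR$ be the kernel of $\fF\to\fG$.

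This map is onto. Indeed its image surjects onto $G$, and it then surjects onto the Frattini quotient of $\fG_L$, because $L$ has no unramified quadratic extension split at $\Sigma$. We lift each $\varphi_p$ to $\fF$, keeping the name, and put $r_p=\varphi_p\tau_p\varphi_p^{-1}\tau_p^{-p}\in\fR$.

\begin{lemma}\label{lem:pres}
The group $\fR$ is normally generated by the $r_p$ and $O(1)$ further elements $\rho_j$.
\end{lemma}

\begin{proof}
We must bound the dimension of the space of $\fF_L$-invariant homomorphisms $\fR\to\F_2$ killing all conjugates of the $r_p$. Transgression maps it into the finite group of classes in $\mathrm{Br}(L)[2]$ that are trivial outside $\Sigma$. An element of the kernel extends to a character of $\fF_L$, whose value on a conjugate of $\tau_p$ depends only on the associated prime of $L$. As the $\Sigma$-integers of $L$ are principal, some character of $\fG_L$ takes the same values. The difference is a character of $\fF_L$ modulo all conjugates of the $\tau_p$, a fixed finitely generated group.
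\end{proof}

For each place $v$, a class in $H^2(G_v,\mu)$ is represented by an equivariant homomorphism $\nu$ to $\mu$ from the group of relations among the local generators. By Pontryagin duality its invariant is $\nu(r_v)$ for a fixed relation $r_v$, which we regard in $\fR$. For $v=p$ this is the $r_p$ above, up to a universal sign that we absorb in $\mathrm{inv}$. Reciprocity says that
\begin{equation}\label{eq:rec}
\textstyle\sum_v\nu(r_v)=0\quad\text{for every equivariant }\nu\colon\fR\to\mu.
\end{equation}

Let $x\in Z^1(\fG,M^*)$ and let $f\colon\fR\to M$ be an equivariant homomorphism. There is a homomorphism $\nu\colon\fR\to\mu$ with
\begin{equation}\label{eq:nu}
\nu(\gamma\varrho\gamma^{-1})=\gamma\nu(\varrho)+\langle x(\gamma),f(\gamma\varrho\gamma^{-1})\rangle\qquad(\gamma\in\fF,\ \varrho\in\fR),
\end{equation}
since the obstruction lies in $H^1(\fG,\Hom(\fR,\mu))\cong H^3(\fG,\mu)=H^3(G_\Q,\mu)=0$. Put $\beta(x,f)=\sum_v\nu(r_v)$. By \eqref{eq:rec} this is well defined, bi-additive and natural in $M$. For a coboundary $x=\partial u$ we may take $\nu=-\langle u,f\rangle$, so
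\begin{equation}\label{eq:cob}
\textstyle\beta(\partial u,f)=-\sum_v\langle u,f(r_v)\rangle.
\end{equation}

\subsection{Labellings}
Fix submodules $E_0\subseteq E'\subseteq E_1\subseteq E$ and systematic cocycles $x_0$ in $E_0^*$ and $y_0$ in $E/E_1$. A \emph{labelling} consists of
\begin{itemize}
\item local cocycles $y_v$ in $E$ lifting $y_0$, for $v\in S$;
\item lifts to $E'^*$ of the values of $x_0$ on the $\Sigma$-generators and on the $\tau_p$, $p\mid n$.
\end{itemize}
It still makes sense when a prime factor of $n$ is replaced by another of the same type and the same square classes at $\Sigma$. Its values on the generators define cocycles $\tx$, $\ty$ of $\fF$, which we take to vanish on $\tau_p$ for $p\nmid n$. Put $\delta_p=\ty(\sigma_p)-y_p(\sigma_p)$ for $p\mid n$.

The labelling is \emph{valid} for $n$ if $\tx(\fR)=0$, $\ty(\fR)\subseteq E'$ and all $\delta_p\in E'$. Valid labellings correspond to the triples $(x,y,\by)$ in \eqref{eq:Bdef}, for $M=E'$, that lift $x_0$ and $y_0$. For them
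\begin{equation}\label{eq:B}
B=\beta(\tx,\ty|_\fR)-\sum_{p\mid n}\langle\tx(\tau_p),\delta_p\rangle.
\end{equation}
To see this, choose a section $\fG\to\fF$. Take for $h$ its composite with $\ty$, and for $\epsilon$ the composite of its factor set with $\nu$. At places other than the $p\mid n$ we may take $y_v$ equal to $\ty$ on the local generators, and the invariant is $\nu(r_v)$. At $p\mid n$, lift $\ty-y_p$ to the extension of $E'$ by $\mu$ defined by $x$, with values $0$ at $\tau_p$ and $(0,\delta_p)$ at $\varphi_p$. We must subtract the $\mu$-component of its value at $r_p$, and this value is $(1-\tau_p^p)(0,\delta_p)=(\langle x(\tau_p),\delta_p\rangle,2\delta_p)$.

\begin{lemma}\label{lem:norm}
After changing $E$ without changing $E'/E_0\subseteq E_1/E_0$, and adding fixed coboundaries, we may assume that $x_0(\tau)=0$ and $y_0(\tau)=0$. Validity is unaffected, and the $y_p$ remain cocycles modulo $E_0$. Formula \eqref{eq:B} remains true up to one term for each $v\in S$, which depends only on $y_v$ and on $v\in\Sigma$ or the type of $v$.
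\end{lemma}

\begin{proof}
Embed $E$ in a $G$-module in which a lift of $y_0(\tau)$ has the form $2b$, and add $\partial b$ to $\ty$ and to the $y_v$. This does not alter \eqref{eq:B}.

Next write $E$ as a quotient of a free $(\Z/2^s)[G]$-module with $s$ large. Replace $E_0,E',E_1$ by their preimages, and fix lifts of all values. Now there is $u\in E'^*$ with $2u|_{E_0}=x_0(\tau)$, and we add $\partial u$ to $\tx$. The new $x_0$ is systematic because $2^{N+1}$ kills $u|_{E_0}$. We have $\ty(r_p)=2\delta_p+y_p(r_p)$, where $y_p(r_p)=2y_p(\sigma_p)+(g_p-1)y_p(\tau_p)\in E_0$. So by \eqref{eq:cob} the right side of \eqref{eq:B} changes by $-\sum_{v\in S}\langle u,y_v(r_v)\rangle$.
\end{proof}

We make this normalisation whenever we use labellings. Since $\tau$ is central and acts by $-1$, both $x_0$ and $y_0$ are now cocycles of $G$ killed by $2$. Thus $\tx(\tau_p)$ kills $E_0$, all values of $\tx$ kill $2E_0$, and $\ty(\tau_p)$ and all values of $2\ty$ lie in $E_1$.

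Put $\bar E=E_1/(E_0+2E_1)$. Then $2\ty$ induces a cocycle $\eta\colon G\to\bar E$ that depends only on $y_0$. The \emph{labels} of $p\mid n$ are $\bar x_p=\tx(\tau_p)\in(E'/E_0)^*$ and the image $\bar y_p\in\bar E$ of $\ty(\tau_p)$. We have
\begin{equation}\label{eq:fix}
g_p\bar y_p+\eta(g_p)=\bar y_p.
\end{equation}

\subsection{Magnus expansions}
Single out prime factors $\bp=(p_1,\dots,p_d)$ of $n$, and put $[d]=\{1,\dots,d\}$. Introduce letters $\sX_{i,\gamma}$ of \emph{index} $i$, for $\gamma\in G/\langle g_{p_i}\rangle$, and put $\sX_i=\sX_{i,1}$. Let $\mathcal A$ be the free associative $\F_2$-algebra on the letters, modulo the words in which an index is repeated. The group $G$ permutes the letters.

Consider the homomorphism $\fF\to\mathcal A^\times\rtimes G$ sending $\tau_{p_i}$ to $1+\sX_i$, and every other generator to its image in $G$. Write $m_\bp(w)\in\mathcal A$ for its first component. We denote the coefficient of a word $\bb$ in $a\in\mathcal A$ by $a[\bb]$. If $\bb$ ends in $\sX_{i,\gamma}$, put
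\[
\lambda(\bb)=\gamma\bar y_{p_i}+\eta(\gamma)\in\bar E.
\]
This is well defined by \eqref{eq:fix}. It is the image of $\ty(w\tau_{p_i}w^{-1})$ for any $w$ above $\gamma$.

For $I\subseteq[d]$ define a character $\chi_I$ of $\fF$ and $\chi_I$-twisted cocycles $\tx_I,\ty_I$ by switching off the primes $p_i$ with $i\notin I$. That is, they take the values $1,0,0$ on these $\tau_{p_i}$, and agree with $\chi_n,\tx,\ty$ on the other generators. Define $m_I$ from $m_\bp$ in the same way.

\begin{lemma}\label{lem:exp}
For $w\in\fF$ there are elements $c_J(w)$ with $\ty_I(w)=\sum_{J\subseteq I}c_J(w)$, where $c_J$ does not depend on the $p_i$ with $i\notin J$. For $J\neq\emptyset$,
\[
c_J(w)\equiv2^{|J|-1}\sum_{\bb}m_\bp(w)[\bb]\,(\lambda(\bb)+\eta(w))\pmod{2^{|J|-1}(E_0+2E_1)},
\]
where $\bb$ runs over the words with index set $J$. For $q\mid n$ there is an expansion of the same kind for $\ty(\sigma_q)$, with $m_\bp(\varphi_q)$ in place of $m_\bp(w)$ and $\bar y_q$ in place of $\eta(w)$. If $2E'\subseteq E_0$, the corresponding expansion of $\tx_I(w)$ has only terms with $|J|\le1$.
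\end{lemma}

\begin{proof}
By continuity we may take $w=\prod_l(u_l\tau_{p_{i_l}}u_l^{-1})\cdot w_0$, where the $u_l$ and $w_0$ are words in the other generators. Let $\varepsilon_i$ be the indicator of $i\in I$, and let $\lambda_l=\ty(u_l\tau_{p_{i_l}}u_l^{-1})\in E_1$. Then
\[
\ty_I(w)=\sum_l\varepsilon_{i_l}\lambda_l\prod_{l'<l}(1-2\varepsilon_{i_{l'}})+\ty(w_0)\prod_l(1-2\varepsilon_{i_l}),\qquad m_\bp(w)=\prod_l(1+\sX_{i_l,u_l}).
\]
Multiply out and compare. A subsequence with index set $J$ and a repeated index contributes an element of $2^{|J|}E_1$.

Next, $\ty(\sigma_q)=\ty(\varphi_q)-\frac12(1-\chi_n(\varphi_q))g_q\ty(\tau_q)$. Expanding $\chi_I(\varphi_q)=\pm\prod_l(1-2\varepsilon_{i_l})$ adds $g_q\bar y_q$ to $\eta(g_q)$, and we use \eqref{eq:fix}. The same computation applies to $\tx$, with $(E'/E_0)^*$ in the role of $E_1$.
\end{proof}

\subsection{The alternating sum over a cube}
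Suppose now that $2^kE_1\subseteq E_0$ and $E'=E_0+2^{k-1}E_1$, where $k\ge1$. Put $A=E'/E_0$ and $d=k+1$. Fix a labelling. Let $p_1,\dots,p_d$ vary over disjoint sets of primes, keeping their types and their square classes at $\Sigma$, and keep the other factors of $n$ fixed. Assume that $p_1,\dots,p_k$ are split. Write $(\bar x_i,\bar y_i)$ for the labels of $p_i$.

The \emph{$i$-th colour} of $\bp$ is the list of the values of $\chi_I,\tx_I,\ty_I,m_I$, for all $I\not\ni i$, at the $\rho_j$ and at the $\varphi_q$ with $q\mid n$, $q\ne p_i$. The primes $q$ are listed by their position. This colour does not depend on $p_i$. A \emph{cube} consists of the $2^d$ tuples $\bp^\omega=(p_i^{\omega_i})_i$, $\omega\in\{0,1\}^d$, where $p_i^0\ne p_i^1$.

\begin{proposition}\label{prop:cube}
Validity of the labelling depends only on the colours of $\bp$. There is a linear form $\Phi\colon\mathcal A\to\F_2$, supported on the words with index set $[k]$ and depending only on $x_0$, $y_0$, the type of $p_d$ and the $(\bar x_i,\bar y_i)$, with the following properties.

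\textup{(a)} If the vertices of a cube have the same colours and the labelling is valid there, then
\[
\sum_\omega(-1)^{|\omega|}B(\bp^\omega)=\sum_\omega\Phi\big(m_{\bp^\omega}(\varphi_{p_d^{\omega_d}})\big).
\]

\textup{(b)} If $k=1$, then $\Phi(\sX_{1,\gamma})=\langle\bar x_2,\gamma\bar y_1\rangle+\langle\gamma\bar x_1,\bar y_2\rangle+F_1(\bar x_1,\bar y_1)+F_2(\bar x_2,\bar y_2)$, where the functions $F_i$ depend only on $x_0,y_0,\gamma$ and the type of $p_2$.

\textup{(c)} If $k\ge2$, adding $\xi$ to $\bar x_d$ adds $\langle\xi,2^{k-1}(\bar y_{k-1}+\bar y_k)\rangle$ to $\Phi([\sX_1,[\sX_2,\dots[\sX_{k-1},\sX_k]\dots]])$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:pres}, validity is a condition on $\ty(\rho_j)$ and $\delta_q$ modulo $E'$, and on $\tx(\rho_j)$ and $\tx(r_q)$. Modulo $E'$ the expansions of Lemma \ref{lem:exp} have only terms with $|J|\le d-2$. The expansion of $\tx(\rho_j)$ has only terms with $|J|\le 1$. Finally $\tx(r_q)=2\tx(\varphi_q)+(g_q-1)\bar x_q$ depends only on the labelling. This proves the first claim. Now take a cube as in (a).

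\emph{Step 1: reciprocity.} Define $m$ like $m_\bp$, but sending both $\tau_{p_i^0}$ and $\tau_{p_i^1}$ to $1+\sX_i$. The part of $m(w)$ with index set $J$ is the sum, over $(\omega_i)_{i\in J}$, of the corresponding parts of the $m_{\bp^\omega}(w)$. Let $P$ be the span of the words of length $d$. It is a free $\F_2[G]$-module because $p_1$ is split. As the colours agree, $m(\rho_j)\in1+P$ and
\[
m(\varphi_{p_i^a})=1+w_i^a+(\text{words containing the index }i),
\]
where $w_i^a$ is a sum of words with index set $[d]\setminus\{i\}$. Hence $m(r_{p_i^a})=1+[w_i^a,\sX_i]$, while $m(r_v)=1$ at all other places. By Lemma \ref{lem:pres}, $f=m-1$ is an equivariant homomorphism $\fR\to P$.

Put $w_i=w_i^0+w_i^1$. For a word $b_1\cdots b_d$ whose first letter has index $i$, put
\[
\kappa(b_1\cdots b_d)=\sum_{\gamma\in G,\ \gamma b_1=\sX_i}w_i[\gamma(b_2\cdots b_d)].
\]
Apply \eqref{eq:rec} to the sum of the coefficients of $f$ over a $G$-orbit of words. This gives $\kappa(b_1\cdots b_d)=\kappa(b_db_1\cdots b_{d-1})$. For $i\le k$ we have $w_i[\bb]=\kappa(\sX_i\bb)$. Rotating the letter of index $d$ to the front, we see that $w_i$ is a fixed linear function of $w_d$.

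\emph{Step 2: the local terms of \eqref{eq:B}.} Each $\bar x_q$ kills $E_0\supseteq2^kE_1$, so only the terms with $|J|\le k$ in the expansion of $\delta_q$ matter. Such a term involves all $d$ variables only if $q=p_i$ and $J=[d]\setminus\{i\}$. So the local terms contribute
\begin{equation}\label{eq:loc}
\sum_i\sum_\bb w_i[\bb]\,\big\langle\bar x_i,2^{k-1}(\lambda(\bb)+\bar y_i)\big\rangle.
\end{equation}

\emph{Step 3: the global term.} Write $\tx_\omega,\ty_\omega$ for the cocycles at $\bp^\omega$. The maps $\fR\to A$ induced by the $\ty_\omega$ all coincide. Indeed they agree on the $\rho_j$, since the colours agree and $c_{[d]}\in E_0$, and they kill the $r_q$, since $2\delta_q\in E_0$. Also $\sum_\omega(-1)^{|\omega|}\tx_\omega(\gamma)=0$ by Lemma \ref{lem:exp}. Therefore, for $\gamma\in\fF$ and $\varrho\in\fR$,
\[
\sum_\omega(-1)^{|\omega|}\langle\tx_\omega(\gamma),\ty_\omega(\varrho)\rangle
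=\Big\langle x_0(\gamma),\sum_\omega(-1)^{|\omega|}\ty_\omega(\varrho)\Big\rangle
=\Big\langle x_0(\gamma),2^k\sum_\bb f(\varrho)[\bb]\lambda(\bb)\Big\rangle.
\]
Let $\bb_{(1)}$ be the letter of index $1$ in $\bb$. Define $\Theta\colon P\to E_0/2E_0$ by $\Theta(\bb)=2^k(\lambda(\bb)+\lambda(\bb_{(1)}))$. This is $G$-equivariant, as the two contributions of $\eta$ cancel. The function $\bb\mapsto\lambda(\bb_{(1)})$ factors through the commutative quotient of $\mathcal A$. There $m(\varrho)$ is a product of commuting involutions $1+\sX_{i,\gamma}$ and has no linear part, so it equals $1$. Hence the last display equals $\langle x_0(\gamma),\Theta f(\varrho)\rangle$.

By \eqref{eq:nu}, the alternating sum of the global terms is thus $\beta(\Theta^*x_0,f)$. Since $P$ is free, the cocycle $\Theta^*x_0\in Z^1(G,P^*)$ is a coboundary $\partial u$. We choose $u$ by a fixed linear section of $\partial$, so that it is an affine function of $(\bar y_1,\dots,\bar y_d)$. By \eqref{eq:cob} the global terms contribute
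\begin{equation}\label{eq:glob}
\sum_i\langle u,[w_i,\sX_i]\rangle.
\end{equation}

By Step 1 the sum of \eqref{eq:loc} and \eqref{eq:glob} is a linear form $\Phi$ in $w_d$, which proves (a). If $k=1$, then $w_1[b]=\sum_{\gamma b=\sX_2}w_2[\sX_{1,\gamma}]$, which gives (b). For (c), note that $\bar x_d$ occurs only in the term $i=d$ of \eqref{eq:loc}. The bracket contains one word ending in $\sX_{k-1}$, one ending in $\sX_k$, and an even number ending in each other letter.
\end{proof}

\section{Grids}\label{s:grids}

We divide the family into product sets, as in \cite{Sm2}. Put $T=\log\log X$. A prime is \emph{small} if it is at most $\exp(T^4)$, and \emph{large} otherwise. Cut the large primes into intervals $(Q,Q(1+e^{-T})]$. A \emph{cell} is the set of primes in one interval with a given type and given square classes at $\Sigma$. A \emph{grid} is a set of integers $n'p_1\cdots p_r$ in our family, where $n'$ is fixed and has no large prime factor, and the $p_i$ run over cells from distinct intervals.

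The two \emph{windows} are $T/8\le\log\log p\le T/4$ and $3T/4\le\log\log p\le T$. A grid contained in $[-X,X]$ is \emph{good} if
\begin{itemize}
\item $r\le2T$, the number of small prime factors is at most $10\log T$, and each cell has at least $Qe^{-3T}$ elements;
\item there are at least $cT$ cells of each type, and at least $cT$ split cells in each window;
\item $|\sum_ga_g\omega_g(n)|\ge T^{1/4}$ for all nonzero integer vectors $(a_g)$ with $|a_g|\le H(X)$.
\end{itemize}
If $H(X)\to\infty$ slowly enough, the good grids contain a proportion $1-o(1)$ of the family. Indeed there are $O(e^{2T})$ cells, so the primes in deficient cells have reciprocal sum $O(e^{-T})$. A proportion $O(Te^{-T})$ of the $n$ have two prime factors in one interval or are too close to $\pm X$. The rest follows from Tur\'an's variance estimate and the Erd\H{o}s--Kac theorem, by which the normalised $\omega_g(n)$ are asymptotically independent Gaussians.

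On a good grid, a fixed Selmer module has either $|t|\ge T^{1/4}$ or $t_g=0$ for all $g$. We note once and for all that a grid has $e^{O(T)}$ labellings.

We now choose the presentation at random. Independently for each $p$, choose the embedding of $G_p$ uniformly among those with $g_p\in\mathcal C$. Then choose the lifts $\varphi_p\in\fF$ independently and uniformly in their cosets of $\fR$. Probabilities and means refer to these choices, and to $n$ uniform in a good grid or in the union of the good grids. \emph{With high probability} means outside an event of probability $O(\exp(-cT^{1/4}))$ in the union.

\subsection{Toolbox}
We use three standard results.
\begin{itemize}
\item[(T1)] For a function $F$ on a product of $d$ finite sets, let $\|F\|^{2^d}$ be the mean of $\prod_\omega F(\bp^\omega)$ over all $\bp^0,\bp^1$, with the factors of odd $|\omega|$ conjugated. If $|b_i|\le1$ and $b_i$ is independent of the $i$-th variable, then the mean of $F\prod_ib_i$ has modulus at most $\|F\|$. This is repeated Cauchy--Schwarz; see \cite{Go}.
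\item[(T2)] Let $F$ be a bounded class function on the Galois group of a field of bounded degree and discriminant $D$, orthogonal to all one-dimensional characters. Then $\sum_{q\le Y}F(\mathrm{Frob}_q)\ll Y\exp(-c\sqrt{\log Y})$ for $\log Y\gg(\log|D|)^2$. This is \cite[Theorem 9.2]{LO}, as an exceptional zero belongs to a one-dimensional character \cite{St}.
\item[(T3)] Take at most $R^2$ distinct quadratic characters $\theta$ of a fixed number field, with conductors of norm $R^{O(1)}$. For $Y\ge R^{C}$ with $C$ large, we have $\sum_\theta|\sum_{N\mathfrak a\le Y}b_{\mathfrak a}\theta(\mathfrak a)|^2\ll Y\sum|b_{\mathfrak a}|^2$. This follows by duality from Landau's bound $R^{O(1)}Y^{1-c}$ for nonprincipal character sums.
\end{itemize}

\subsection{Oscillation}

\begin{lemma}\label{lem:box}
Let $\cP_1,\dots,\cP_k,\mathcal Q$ be distinct cells of a good grid. Let $\Phi$ be a linear form supported on the words with index set $[k]$. Assume one of the following:
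\begin{itemize}
\item[\textup{(i)}] $k=1$ and $\Phi\ne0$;
\item[\textup{(ii)}] $k\ge2$, all the cells are split, the $\cP_i$ lie in the first window, $\mathcal Q$ lies in the second, and $\Phi([\sX_1,[\sX_2,\dots[\sX_{k-1},\sX_k]\dots]])\ne0$.
\end{itemize}
Put $F(\bp,q)=\psi(\Phi(m_\bp(\varphi_q)))$. Then $\|F\|^{2^{k+1}}$ has expectation $O(\exp(-T^3))$.
\end{lemma}

\begin{proof}
Repeated primes contribute negligibly. So we must bound the mean over cubes in $\prod\cP_i$ of $\big||\mathcal Q|^{-1}\sum_q\psi(\Phi(m(\varphi_q)))\big|^2$, with $m$ as in Step 1 above.

Fix a cube and the embeddings at its primes. Kill all other $\tau_p$ in $\fF$ and $\fG$. The images of the $\varphi_q$ are then independent, and each is a uniform lift of a uniform conjugate of Frobenius lying above $g_q$. It therefore suffices to bound the mean over $q\in\mathcal Q$ of the expectation $F_0(q)$ of $\psi(\Phi(m(\varphi_q)))$.

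(ii) Map $\fF$ to $(\mathcal A^\times\rtimes G)\times G'$, where $G'$ is the abelian Galois group that detects the square classes at $\Sigma$. The image modulo the image of $\fR$ is the Galois group of a field of bounded degree with $\log|D|\ll e^{T/4}$. The product of $F_0$ with the indicator of the conditions defining $\mathcal Q$ is a class function on this group. Multiplication by the iterated commutator of the $\tau_{p_i^0}$ preserves these conditions and all one-dimensional characters, and it changes the sign of $\psi(\Phi(m(\cdot)))$. So (T2) applies and gives the result.

(i) Let $g$ be the type of $\mathcal Q$. Here $m-1$ is a cocycle, and it maps $\fF_L$ onto the span of the letters. If $\Phi$ is not $g$-invariant, averaging over conjugation by $\fF_L$ gives $F_0=0$. If $\Phi\circ m$ is nonzero on $\fR$, averaging over lifts gives $F_0=0$. Otherwise $\psi\circ\Phi\circ m$ is a quadratic character $\theta$ of $L^{\langle g\rangle}$. Outside $\Sigma$ it ramifies above exactly the two primes $p_1^0,p_1^1$, so distinct pairs give distinct characters. We have $\sum_qF_0(q)=\sum_{\mathfrak q}b_{\mathfrak q}\theta(\mathfrak q)$, a sum over primes of norm in $\mathcal Q$, with fixed weights $b_{\mathfrak q}\in[0,1]$ of total $|\mathcal Q|$.

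We finish with Linnik's device of taking powers. Let $R$ and $Q$ be the left endpoints of the intervals of $\cP_1$ and $\mathcal Q$, and let $j$ be minimal with $Q^j\ge R^C$. Apply (T3) to the $j$-th power of the sum. The number of $\theta$ for which the sum exceeds $Q\exp(-T^3)$ in modulus is then $\ll(2j\exp(2T^3))^j$. As $j\ll1+T^{-4}\log R$ and $\log R\ge T^4$, this is $O(R^{1/2})$, which is negligible compared with $|\cP_1|^2$.
\end{proof}

\begin{corollary}\label{cor:cancel}
Fix a labelling on a good grid, in the setting of Proposition \ref{prop:cube}. Suppose that, for some choice of $d$ cells, the form $\Phi$ satisfies \textup{(i)} or \textup{(ii)}. Then $1_{\rm valid}\,\psi(B)$ has mean $O(\exp(-T^2))$ on the grid.
\end{corollary}

\begin{proof}
Fix the other primes and split the sum according to the $e^{O(T)}$ possible colours. For a valid choice of colours let $b_i$ be the indicator of the $i$-th one. The mean of $\psi(B)\prod b_i$ is at most its box norm. In the mean over cubes defining this norm, Proposition \ref{prop:cube}(a) lets us replace $\psi(B)$ by $F$, apart from the negligible terms with a repeated prime. Now fix $\bp^1$. Every factor other than $F(\bp^0)$ omits one of the variables $p_i^0$, so the mean is at most $\|F\|$ by (T1). We conclude by Lemma \ref{lem:box} and Jensen's inequality.
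\end{proof}

\subsection{Typical Selmer cocycles}
For $y\in Z^1_S(E)$, let $U'(y)\subseteq U(y)$ be generated by the differences of the values of $y$ on all conjugates of the $\tau_p$, for large $p\mid n$. It is a submodule.

\begin{lemma}\label{lem:small}
With high probability, $U'(y)=U(y)$ for every $y\in Z^1_S(E)$ such that $y(\sigma_p)=0$ for all large split $p\mid n$.
\end{lemma}

\begin{proof}
Consider the homomorphism $(y,\chi_n)\colon G_L\to(E/U'(y))\rtimes\{\pm1\}$. All the conjugates in question map to one involution, which is therefore central in the image. Dividing by it gives a surjection $G_L\to U(y)/U'(y)$. If the target is nonzero, we obtain a quadratic character $\theta\ne1$ of $L$ that is unramified outside $\Sigma$ and $n'$, and trivial above every large split $p\mid n$.

Given $n'$ there are $T^{O(1)}$ candidates for $\theta$, each of conductor $\exp(O(T^5))$. For each of them,
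\[
\sum_{N\mathfrak p\le X}\theta(\mathfrak p)/N\mathfrak p=\log L(1+1/\log X,\theta)+O(1)\le O(\log T).
\]
So the large split $p\le X$ above which $\theta$ is nontrivial have reciprocal sum $\gg T$. By the upper bound sieve, $O(Xe^{-cT}/|n'|)$ multiples of $n'$ avoid them. Finally $\sum1/|n'|\ll T^4$.
\end{proof}

The values $y(\tau_p)$, $p\mid n$, lie in one coset of $U(y)$. We call $y$ \emph{generic} if every element of this coset, taken modulo $2U(y)$, occurs for at least $T^{1/2}$ split primes in each window.

\begin{proposition}\label{prop:typ}
Restrict to the good grids on which $E$ is nonpositive. Then every fixed moment of $|Z(E)|$ is $T^{O(1)}$. With high probability, every $y\in Z(E)$ is generic and has $U(y)$ balanced.
\end{proposition}

\begin{proof}
We first prove a claim about an arbitrary Selmer module $E$ and a submodule $U\subseteq E[2]$. On a good grid, the mean number of $y\in Z(E)$ with $U(y)\subseteq E[2]$ and $U'(y)=U$ is
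\begin{equation}\label{eq:first}
\ll T^{O(1)}2^{t(U)}+\exp(-T^{3/2}).
\end{equation}
If we count only non-generic $y$ with $U(y)=U$, the first term gains a factor $e^{-cT}$.

Take $E_0=0$ and $E_1=E[2]$. Fix $y_0$, the values of $y$ on the $\Sigma$-generators and at the small primes, and the common class modulo $U$ of the large labels. There are $T^{O(1)}$ choices. For large $q$, Lemma \ref{lem:exp} shows that the class of $\ty(\sigma_q)$ modulo $U$ depends only on $q$. So the local condition at $q$ confines $(\bar y_q,\ty(\sigma_q))$ to a set depending only on $q$, which is empty or a coset of $Z_q(U)$. Put $U_q=\{s:(0,s)\in Z_q(U)\}$. The condition then says two things: $\bar y_q$ lies in a set of at most $|Z_q(U)|/|U_q|$ elements, and $\ty(\sigma_q)$ lies in a coset of $U_q$ determined by $q$ and $\bar y_q$.

For each assignment of large labels satisfying \eqref{eq:fix} and giving $U'=U$, choose a bounded set $J$ of large primes such that the differences of $\lambda$ on their letters generate $U$. Drop the second condition for $q\in J$, and detect it for the other large $q$ by characters $\xi_q$ of $U/U_q$.

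Suppose that some $\xi_q\ne0$. Then $\Phi(b)=\xi_q(\lambda(b)+\bar y_q)$ is nonzero on a letter $b$ of some $p\in J$. By Lemma \ref{lem:exp}, $\psi(\Phi(m_p(\varphi_q)))$ is the only factor that depends on both $p$ and $q$. These terms are negligible by (T1) and Lemma \ref{lem:box}. The trivial characters contribute $\ll\prod_q|Z_q(U)|/|U|$ in total, which proves \eqref{eq:first}. At a split prime either all $|U|$ labels are allowed or none is, so non-generic assignments make up a proportion $O(e^{-cT})$. This proves the claim.

Now let $E$ be nonpositive. As $|Z(E)|\le|Z(E[2])|^N$, the moment bound follows from \eqref{eq:first} for powers of $E[2]$. Suppose that $t(U(y))<0$, and let $V\subseteq U(y)$ be maximal with $t(V)=0$. For a suitable $j$, the cocycle $y'=2^jy\in Z(E/V)$ has $U(y')$ nonzero and killed by $2$. By maximality $t(U(y'))\le-T^{1/4}$. Lemma \ref{lem:small} and \eqref{eq:first} rule this out with high probability. If $U(y)$ is balanced, then so is $U(y)/2U(y)$ by Lemma \ref{lem:opt}. Genericity follows from the second part of the claim, applied to $E/2U(y)$.
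\end{proof}

\section{\texorpdfstring{The distribution of the sizes of $Z(E)$}{The distribution of the sizes of Z(E)}}\label{s:mean}

Fix a Selmer module $E$. Its optimal submodules are constant on each grid. Write $F\approx F'$ if the modulus of the mean of $(F-F')/2^{t_{\max}(E)}$ on a good grid is $o(1)$ on average over the good grids, weighted by size. A statement about given optimal submodules refers to the grids on which they are optimal.

\begin{theorem}\label{thm:mean}
If $E$ is asymmetric, then
\[
|Z(E)|\approx\sum_{U\ \mathrm{optimal}}\cT(U)\sum_{x\in Z_{\rm sys}(U^*)}\ \sum_{y\in Z_{\rm sys}(E/U)}\psi(\CT(x,y)).
\]
\end{theorem}

For optimal $E_0\subseteq E'\subseteq E_1$ put
\[
\mathcal S(E_0,E_1)=\cT(E')\sum_{x,y}\psi(\CT(x,y)),
\]
summed over $x\in Z(E'^*)$ and $y\in Z(E/E')$ with $U(x)\subseteq(E'/E_0)^*$ and $U(y)\subseteq E_1/E'$. By Lemma \ref{lem:shift} this does not depend on $E'$. Let $\mathcal S^\circ(E_0,E',E_1)$ be the part of the sum in which both inclusions are equalities. These sums are at most $\cT(E')|Z(E'^*)||Z(E/E')|$. So by Proposition \ref{prop:typ} and Cauchy--Schwarz, identities between such sums that hold with high probability hold in the sense of $\approx$.

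\subsection{Exponent at least four}

\begin{proposition}\label{prop:high}
Let $E$ be asymmetric, and let $E_1/E_0$ have exponent $2^k\ge4$. Then $E'=E_0+2^{k-1}E_1$ is optimal and $\mathcal S^\circ(E_0,E',E_1)\approx0$.
\end{proposition}

\begin{proof}
Optimality follows from Lemma \ref{lem:opt}(b). Put $A=E'/E_0$, and fix the systematic images $x_0,y_0$ of $x,y$. Regard $(x,y)$ as a Selmer cocycle of the nonpositive module $E'^*\oplus E/E'$. With high probability it is generic and $U(x,y)$ is balanced.

For a pair counted by $\mathcal S^\circ$, the module $U(x,y)$ surjects onto $A^*$ and onto $E_1/E'$. By \eqref{eq:tate} we have $Z_\iota(A^*)=\{(\xi,\xi):\xi\in A^*\}$. By Lemma \ref{lem:opt}(b) each $(\xi,\xi)$ lifts to $Z_\iota(U(x,y))$, and by asymmetry the value of the lift at $\sigma_p$ is $(\xi,0)$. Hence $U(x,y)=A^*\oplus E_1/E'$. So with high probability the pairs counted are exactly those whose labels take every value in $A^*\times\bar E$ at $T^{1/2}$ or more split primes in each window. (Such a pair is counted, by Nakayama's lemma.)

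By Theorem \ref{thm:PT}(a), averaging $\psi(B(x,\by))$ over the lifts $y_v\in Z_v(E)$ of $y$ detects whether $x\in Z^1_S(E'^*)$ lies in $Z(E'^*)$. It therefore suffices to show that Corollary \ref{cor:cancel} applies to every labelling with labels as above. Choose split cells $\cP_1,\dots,\cP_k$ in the first window and $\xi\in A^*$ with $\langle\xi,2^{k-1}(\bar y_{k-1}+\bar y_k)\rangle\ne0$. Choose two split cells in the second window with labels $(0,0)$ and $(\xi,0)$. By Proposition \ref{prop:cube}(c), condition (ii) holds for one of them.
\end{proof}

\subsection{Exponent two}

\begin{proposition}\label{prop:low}
Let $A=E_1/E_0$ have exponent $2$. Then $\mathcal S^\circ(E_0,E_1,E_1)\approx F$ for some $F\ll\cT(E_1)$. If $E$ is asymmetric, then $\mathcal S^\circ(E_0,E_1,E_1)\approx\mathcal S(E_0,E_0)$.
\end{proposition}

\begin{proof}
Fix $x_0\in Z_{\rm sys}(E_0^*)$ and $y_0\in Z_{\rm sys}(E/E_1)$. Let $\cX$ be the set of lifts of $x_0$ to $Z^1_S(E_1^*)$, and $\cY$ the set of lifts of $y_0$ to $\prod_{v\in S}Z_v(E)$. For a subset $\cW\subseteq\cX\times\cY$ defined by conditions on the labels $(\bar x_p,\bar y_p)\in A^*\times A$, put
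\[
I(\cW)=|\cY|^{-1}\sum_{(x,\by)\in\cW}\psi(B(x,\by)).
\]
Let $\cX'$ be the set of generic $x\in\cX$ with $U(x)=A^*$. With high probability, the contribution of $(x_0,y_0)$ to $\mathcal S^\circ$ is $\cT(E_1)I(\cX'\times\cY)$.

Put $A_p=\{s:(0,s)\in Z_p(A)\}$ and $D=\prod_{p\mid n}[A:A_p]$. Since all $t_g(A)$ vanish, the labels of $\by\in\cY$ are equidistributed on a set of $D$ values. By \eqref{eq:tate}, averaging over the $y_p$ with a given label confines $\bar x_p$ to a fixed set of at most $[A:A_p]$ values. So only $O(D)$ cocycles $x$ contribute to any $I(\cW)$, and $O(De^{-cT})$ of them lie outside $\cX'$.

\emph{Step 1: unlinked labellings.} By Corollary \ref{cor:cancel} we may discard any labelling for which $\Phi\ne0$ for some pair of distinct large primes, the first of them split. Consider a labelling with $x\in\cX'$ for which all these forms vanish. For each $\xi\in A^*$ choose $h(\xi)$ such that the label $(\xi,h(\xi))$ occurs at two or more large split primes. Put $\alpha(\xi)=h(\xi)+h(0)$. By Proposition \ref{prop:cube}(b), for every large $q$ the value
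\[
\langle\bar x_q,\gamma\alpha(\xi)\rangle+\langle\gamma\xi,\bar y_q\rangle
\]
depends only on $\xi$, $\gamma$ and the type of $q$. Comparing the labels $(\xi',h(\xi'))$ and $(0,h(0))$ gives $\langle\xi',\gamma\alpha(\xi)\rangle=\langle\gamma\xi,\alpha(\xi')\rangle$. So $\alpha\colon A^*\to A$ is linear, symmetric and $G$-equivariant. Taking $\gamma=1$, we find $b=(b_g)\in A^{\mathcal C}$ with
\begin{equation}\label{eq:graph}
\bar y_q=\alpha\bar x_q+b_{g_q}\qquad\text{for all large }q\mid n.
\end{equation}
For each symmetric $G$-homomorphism $\alpha$ and each $b$, let $\cW_{\alpha,b}\subseteq\cX\times\cY$ be defined by \eqref{eq:graph}. These sets are disjoint over $\cX'$, and the $x\notin\cX'$ contribute $T^{O(1)}e^{-cT}$ to each $I(\cW_{\alpha,b})$. So we may replace $I(\cX'\times\cY)$ by $\sum_{\alpha,b}I(\cW_{\alpha,b})$. Trivially $I(\cW_{\alpha,b})\ll T^{O(1)}$.

\emph{Step 2: Gauss sums.} Let $g=1$, or $g=\iota$ if $E$ is asymmetric. Let $\Xi$ be the group of $\xi\in Z^1_S(A^*)$ that are locally coboundaries at $\Sigma$ and ramify only at large primes of type $g$. Write $\xi_p=\xi(\tau_p)$. By Lemma \ref{lem:pres}, the vectors $(\xi_p)_p$ indexed by these primes form a subgroup of bounded index.

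The group $\Xi$ acts on $\cW_{\alpha,b}$, taken modulo $\prod Z_v(E_0)$, by $x\mapsto x+\xi$ and $y_p\mapsto y_p+(\alpha\xi_p,0)$. This adds to $B$ a linear function of $\xi$ and the quadratic form $\sum_p(\xi,(\alpha\xi_p,0))_p$. By \eqref{eq:tate} and reciprocity for $\xi\cup\alpha\xi'$, the polarisation of this form is
\[
\sum_p\big(\langle\xi(\sigma_p),\alpha\xi'_p\rangle+\langle\xi'(\sigma_p),\alpha\xi_p\rangle\big)=\sum_p\tfrac{p-1}2\langle\xi_p,\alpha\xi'_p\rangle.
\]
If $g=\iota$ and $\alpha\ne0$, it has rank $\gg T$. Hence $I(\cW_{\alpha,b})\ll e^{-cT}$ when $E$ is asymmetric and $\alpha\ne0$.

If $g=1$, the change in $B$ is linear in $\xi$, and only the pairs $(x,\by)$ for which it vanishes contribute. Take two such pairs with the same $x$. The difference of the two tuples $\by$ is orthogonal to $\Xi$. By Poitou--Tate duality there is $a\in Z^1_S(A)$ that has the same labels as this difference and is trivial at the large split primes. Its large labels vanish, so with high probability all its labels vanish, by Lemma \ref{lem:small}. Thus each $x$ occurs with at most one of the $D$ label vectors of $\by$, and $I(\cW_{\alpha,b})\ll1$. This proves the first assertion.

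\emph{Step 3: the main term.} We have $\sum_bI(\cW_{0,b})=I(\cX\times\cY')$, where $\cY'$ consists of the tuples whose large labels depend only on the type. We claim that
\begin{equation}\label{eq:main}
\cT(E_1)I(\cX\times\cY')=\cT(E_0)\sum_y\psi(\CT(x_0,y)),
\end{equation}
summed over the lifts $y\in Z(E/E_0)$ of $y_0$ whose large labels depend only on the type.

Let $Z^0\subseteq Z^1_S(A)$ consist of the cocycles that are coboundaries at every $v\in S$. Suppose that $\cX$ is empty. Theorem \ref{thm:PT}(c), for $E_1$ with the conditions $Z_v(E_0)+B^1(G_v,E_1)$, shows that $\CT(x_0,\cdot)$ is nontrivial on $Z^0$. Translation by $Z^0$ preserves labels, so both sides of \eqref{eq:main} vanish.

Otherwise $\cX$ is a coset of $Z^1_S(A^*)$, so $|\cX|=|Z^0|\prod_v|A|/|B^1(G_v,A)|$ by \eqref{eq:GW}. By Theorem \ref{thm:PT}(b), the sum over $x$ vanishes unless $\by$ modulo $E_0$ agrees with a global lift $y$ of $y_0$, up to local coboundaries of $A$. In that case there are $|Z^0|$ such $y$, and $B(x,\by)=\CT(x_0,y)$ for all $x$. Each $y$ arises from $\prod_v|Z_v(E_0)||B^1(G_v,A)|$ tuples $\by$. Since $|\cY|=\prod_v|Z_v(E_1)|$, we obtain \eqref{eq:main}.

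By Proposition \ref{prop:typ}, with high probability the $y$ in \eqref{eq:main} are exactly the systematic lifts of $y_0$. Summing over $x_0$ and $y_0$ gives $\mathcal S(E_0,E_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
We prove by induction on $|E_1/E_0|$ that
\begin{equation}\label{eq:ind}
\mathcal S(E_0,E_1)\approx\sum_{E_0\subseteq U\subseteq E_1}\mathcal S(U,U),\qquad
\mathcal S^\circ(E_0,E',E_1)\approx\sum_{\substack{U\cap E'=E_0\\U+E'=E_1}}\mathcal S(U,U),
\end{equation}
where all submodules are optimal. This is trivial for $E_0=E_1$. By Proposition \ref{prop:typ},
\begin{equation}\label{eq:dec}
\mathcal S(E_0,E_1)\approx\sum_{E_0\subseteq E_0'\subseteq E'\subseteq E_1'\subseteq E_1}\mathcal S^\circ(E_0',E',E_1').
\end{equation}
Given the induction hypothesis, the first relation in \eqref{eq:ind} is therefore equivalent to the second for any one $E'$. Let $2^k$ be the exponent of $E_1/E_0$, and take $E'=E_0+2^{k-1}E_1$. If $k=1$, the only $U$ in the second sum is $E_0$, and we use Proposition \ref{prop:low}. If $k\ge2$, there is no such $U$ by Nakayama's lemma, and we use Proposition \ref{prop:high}.

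Finally let $U_-$ and $U_+$ be the least and greatest optimal submodules. By Lemma \ref{lem:shift}, $|Z(E)|$ is given by the sum defining $\mathcal S$ with no restriction on $U(x)$ and $U(y)$. So $|Z(E)|\approx\mathcal S(U_-,U_+)$ by Proposition \ref{prop:typ}.
\end{proof}

\subsection{From moments to distributions}
Put $R(E)=|Z(E)|/2^{t_{\max}(E)}$. This is a power of $2$, and $R(E)\gg1$ by \eqref{eq:GW}. A \emph{region} is a set of $n$ defined by the signs of finitely many integral linear forms in the $\omega_g(n)$. Each region has a density, by the Erd\H{o}s--Kac theorem.

\begin{lemma}\label{lem:conv}
If $E$ is asymmetric and $\Omega$ is a region, then the mean of $1_\Omega R(E)$ over the good grids converges as $X\to\infty$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:mean}, after subdividing $\Omega$, it suffices to treat $1_\Omega\psi(\CT(x_0,y_0))$ for systematic $x_0,y_0$. Take $E_0=E'=E_1=U$, and let $y_p$ depend only on the type of $p$. After normalisation the local terms of \eqref{eq:B} vanish. By Lemma \ref{lem:exp}, $\ty|_\fR$ is modulo $2U$ a sum of equivariant homomorphisms, one fixed and one for each $p\mid n$. Hence $\psi(\CT(x_0,y_0))$ is a constant times a multiplicative function of finite order.

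Detect the class of $n$ at $\Sigma$ by Dirichlet characters. By the continuity theorem for characteristic functions, it suffices to show that the mean of $F(n)\exp(i\sum_gs_g(\omega_g(n)-\delta_gT)/\sqrt T)$ converges. Here $n$ runs over the positive squarefree integers prime to $\Sigma$, $F$ is multiplicative of finite order, the $s_g$ are real, and $\delta_g$ is the density of the type $g$.

If $\sum_{F(p)\ne1}1/p<\infty$, then $F$ is periodic outside a set of arbitrarily small density, and we use the Erd\H{o}s--Kac theorem in progressions. Otherwise $\sum_p(1-\mathrm{Re}\,F(p)p^{-iu})/p$ diverges, locally uniformly in $u\in\mathbb R$. The factors $\exp(is_g/\sqrt T)$ tend to $1$, so the mean tends to $0$ by the quantitative form of Hal\'asz's theorem \cite[III.4]{Te}.
\end{proof}

\begin{theorem}\label{thm:law}
For every Selmer module $E$, the variable $R(E)$ is bounded in probability. If $E=\bigoplus_iE^{(i)}$ is asymmetric, then the vector $(R(E^{(i)}))_i$ converges in distribution.
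\end{theorem}

\begin{proof}
Work in a region of positive density on which the optimal submodules of $E$ are constant. Choose a maximal chain of them, from $U_-$ to $U_+$, with successive quotients $A_j$. Each $A_j$ is balanced and has no nonzero proper balanced submodule, so it is killed by $2$. With high probability, all Selmer cocycles of $U_-^*$ and $E/U_+$ are systematic. Then \eqref{eq:GW} gives
\begin{equation}\label{eq:bound}
R(E)\ll\prod_j|Z(A_j)|.
\end{equation}
Apply \eqref{eq:dec} to the module $A_j$ with $E'=A_j$; this relation does not need asymmetry. By the first assertion of Proposition \ref{prop:low}, $|Z(A_j)|$ has bounded mean. This proves the first claim.

Now let $E$ be asymmetric. Let $A_j'$ be $A_j$ with only coboundaries allowed at $\Sigma$, and put $C_j=(A_j')^*$. By Lemma \ref{lem:opt}(b), the morphisms $C_j\to C_j$ form a finite field, of order $Q_j$ say. Let $m_j$ be the dimension of $Z(C_j)$ over it. By \eqref{eq:GW} and Lemma \ref{lem:conv}, all joint moments of the $R(E^{(i)})$ and the $Q_j^{m_j}$ converge. We must show that any two subsequential limit laws agree. By \eqref{eq:bound}, in such a law the $R(E^{(i)})$ take finitely many values once the $m_j$ are given.

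We first bound the tail of $m=m_j$, dropping the index. A proper balanced submodule of $C^s$ is killed by a nonzero $\F_Q$-linear form. To see this, take the least $l$ for which its projection to $C^l$ is not onto. By Lemma \ref{lem:opt}(b), this projection is the graph of a morphism $C^{l-1}\to C$. So with high probability, a tuple $x\in Z(C)^s$ has $U(x)=C^s$ exactly when it is linearly independent modulo $Z_{\rm sys}(C)$. By Proposition \ref{prop:low} for $(A')^s$, the mean number of such tuples tends to
\begin{equation}\label{eq:inj}
\big(|Z_{\rm sys}(A')|/\cT(A')\big)^s.
\end{equation}
Hence every limit law satisfies $\mathbb P(m\ge s)\le Q^{-s^2+O(s)}$.

The indicator of $m=a$ is a constant times $\prod_{l\ge0,\,l\ne a}(1-Q^{m-l})$. This is a power series in $Q^m$ whose partial sums are $O(Q^{m(m+1)/2})$, and the latter function lies in $L^{3/2}$. By H\"older's inequality and dominated convergence, we may insert the indicators of $m_j=a_j$ into the joint moments one at a time, keeping equality between the two laws. Once all are inserted we are comparing finitely supported measures with the same moments, and these coincide.
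\end{proof}

\begin{remark}\label{rem:CL}
The quotient in \eqref{eq:inj} has the form $Q^u$ with $u\in\Z$. So $Z(C)/Z_{\rm sys}(C)$ has the same limiting moments, and hence the same limiting distribution, as the kernel of a large uniform matrix over $\F_Q$ with $u$ more columns than rows.
\end{remark}

\section{\texorpdfstring{The $2$-class group in the generic case}{The 2-class group in the generic case}}\label{s:class}

Take $L=\widetilde K(\mu_{2^{N+1}})$ with $N>k$. For a $\Z_2[\Gal(\widetilde K/\Q)]$-lattice $\Lambda_0$, spanning $V_0$, put $E_k(\Lambda_0)=2^{-k}\Lambda_0/\Lambda_0$. Let $Z_g$ consist of the cocycles that become coboundaries in $V_0/\Lambda_0$. With any conditions at $\Sigma$ this is a Selmer module, and it is asymmetric if $\sqrt{-1}\notin\widetilde K$.

For a submodule $U=\Lambda'/\Lambda_0$, the group $Z_g(U)$ consists of the $\partial u$ with $u\in V_0/\Lambda_0$ and $2u,(g-1)u\in U$. Counting these gives
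\begin{equation}\label{eq:tg}
t_g(U)=\dim(\Lambda'/2\Lambda')^g-\dim(\Lambda_0/2\Lambda_0)^g.
\end{equation}

\begin{proposition}\label{prop:class}
Let $k\ge0$. For suitable conditions at $\Sigma$, and $100\%$ of the $n$ in our class at $\Sigma$,
\[
|\Cl(K_n)[2^{k+1}]|=C\cdot2^{\ell_1(n)}\,|Z(E_k(\Lambda))|,
\]
where $C$ does not depend on $n$.
\end{proposition}

\begin{proof}
There are finitely many quadratic characters of $K$ unramified outside $\Sigma$. For $100\%$ of $n$, no nontrivial one is locally trivial above all $p\mid n$. We assume this, and identify the dual class group with the group of everywhere unramified characters.

We first show that corestriction maps $\Cl(K_n)^\vee[2^{k+1}]$ onto $\Cl(K)^\vee[2^k]$. For $k\le1$ this is \cite[Lemmas 3.2 and 3.3]{KMS}. The corestriction of an unramified quadratic character is locally trivial above each $p\mid n$, hence trivial. This gives one inclusion. Conversely, give the constant module $\Z/2^{k+1}$ over $K$ the unramified conditions (trivial at infinity), enlarged above the $p\mid n$ by all quadratic characters. The dual Selmer group of its submodule $\Z/2$ vanishes by assumption. So by Theorem \ref{thm:PT}(c), every $\alpha\in\Cl(K)^\vee[2^k]$ equals $2\alpha'$ for a Selmer element $\alpha'$. The restriction of $\alpha'$ to $K_n$ is unramified and has corestriction $\alpha$.

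Next consider $0\to(\Z/2^{k+1})(\chi_n)\to\mathrm{Ind}_{K_n/K}\,\Z/2^{k+1}\to\Z/2^{k+1}\to0$, and give the first term the preimages of the unramified conditions. Its Selmer group maps onto the kernel of corestriction, with a kernel of order $2$. By Shapiro's lemma it is a Selmer group over $\Q$ for $W=2^{-k-1}\Lambda/\Lambda$. Here all cocycles are allowed at $p\mid n$, and the conditions at $\Sigma$ do not depend on $n$.

Multiplication by $2$ identifies $W/W[2]$ with $E_k(\Lambda)$. It matches the conditions at $p\mid n$, because $2$ kills $H^1(G_p,\Lambda\otimes\Q_2/\Z_2)$. We use it to define the conditions at $\Sigma$. The dual Selmer group of $W[2]$ vanishes by assumption, so $Z(W)\to Z(E_k(\Lambda))$ is onto. By \eqref{eq:GW}, its kernel $Z(W[2])$ has order a constant times $2^{\ell_1(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \eqref{eq:tg}, $t_{\max}(E_k(\Lambda))$ equals $\ell_{k+1}(n)-\ell_1(n)$ up to the contribution of the primes in $\Sigma$. On good grids, this contribution is constant on each of finitely many regions. So by Proposition \ref{prop:class}, for $100\%$ of the $n$ in each region,
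\begin{equation}\label{eq:final}
e_{k+1}(n)=\log_2R(E_k(\Lambda))+\text{constant}.
\end{equation}
Apply Theorem \ref{thm:law} and sum over the finitely many classes at $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The proof of Theorem \ref{thm:law} applies within any region. So \eqref{eq:final} shows that $(e_1(n),\dots,e_k(n))$ converges in distribution for every $k$. If $k\ge k_0$ and $\Cl(K_n)$ has no element of order $2^{k+1}$, then $e(n)$ is constant from the $k$-th term on. It therefore remains to prove the bound $O(k2^{-k})$. In the rest of the proof, implied constants depend only on $K$.

An element of order $2^{k+O(1)}$ in $\Cl(K_n)$ gives a class of order $2^{k+O(1)}$ in $H^1(G_\Q,\Lambda\otimes\Q_2/\Z_2)$ that is unramified over $\widetilde K(\sqrt n)$. We project to the irreducible constituents of $\Lambda\otimes\Q$ and take a suitable even multiple. For one of finitely many lattices $\Lambda_0$ with $V_0$ irreducible, we obtain an element of order $2^k$ in the image $\bar Z_k$ of $Z(E_k)$ in $H^1(G_\Q,V_0/\Lambda_0)$. Here $E_k=E_k(\Lambda_0)$ has the following conditions at $\Sigma$. At $\infty$ there is none. At $v\mid2\Delta$, cocycles must vanish on the inertia group of $\widetilde K(\sqrt n)$. The other places are treated like those outside $\Sigma$. The kernel of $Z(E_k)\to\bar Z_k$ has order $|E_k|$, by the count used for \eqref{eq:tg}.

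Since $V_0$ is irreducible, it has finitely many stable lattices up to scaling. Hence $E_k$ has $O(k)$ submodules. Choose $k_1$ such that every class of lattices occurs in $E_{k_1}$, and put $\cT_k=\max_{U\subseteq E_k}\cT(U)$. The factor of $\cT(U)$ at $v\mid2\Delta\infty$ is at most the order of $H^1(I,U)$ for a group $I$ of bounded order, so it is bounded. The other factors depend only on the class of the lattice. Therefore $\cT_k\ll\cT_{k_1}\ll|\bar Z_{k_1}|$. If $k\ge k_1$ and $\bar Z_k$ has an element of order $2^k$, it follows that
\[
|\bar Z_k|\ge2^{k-k_1}|\bar Z_{k_1}|\gg2^k\cT_k.
\]

On the other hand, a systematic cocycle in a module $M$ is determined by its value at $\tau$ up to a cocycle of $G$ in $M[2]$. The number of generators of $G$ is bounded, so $|Z_{\rm sys}(M)|\ll|M|$ for $M$ of bounded rank. Theorem \ref{thm:mean} now shows that the mean of $|\bar Z_k|/\cT_k$ over the good grids has upper limit $O(k)$. Markov's inequality completes the proof.
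\end{proof}

\end{document}
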